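\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
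\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Scaling Limit of Polymers]{Scaling Limit of Polymers in Lower Tail Large Deviation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider exponential last passage percolation from $(0,0)$ to $(n,n)$, conditioned on the last passage time being at most $(4-\delta)n$. Basu, Ganguly and Sly proved that the optimizing path, or polymer, then does not concentrate around any deterministic curve. We determine its scaling limit for every $\delta\in(0,4)$. An explicit lens-shaped region is foliated by analytic curves joining the two endpoints, and the rescaled polymer converges in distribution to one of these curves, chosen according to an explicit law. The midpoint has an elementary limiting density. The gap between $(4-\delta)n$ and the passage time, multiplied by $n$, converges to an exponential variable independent of the curve. The proof combines the Bethe ansatz for TASEP on a ring with convexity and planarity arguments.
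\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main results}

In directed last passage percolation (LPP) the vertices of $\Z^2$ carry independent random weights, and one studies the heaviest up-right path between two points, called the geodesic or polymer. For exponential weights of mean one, the polymer from $(0,0)$ to $(n,n)$ has weight $(4+o(1))n$ \cite{Ro} and stays within $o(n)$ of the diagonal. It stays there also when its weight is conditioned to be macroscopically too large. Deuschel and Zeitouni \cite{DZ} proved this for the Poissonian model and asked what happens when the weight is conditioned to be too small. Basu, Ganguly and Sly \cite{BGS} showed that localization then fails: a thin cylinder around any fixed curve is unlikely to contain the polymer.

Their theorem leaves open whether the rescaled polymer converges, which region it explores, and how random it is. We answer these questions for exponential weights, in the whole lower tail. The polymer converges, and a single uniform random variable determines its limit.

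\subsection{Model Definitions}
Let $\{X_v:v\in\Z^2\}$ be independent exponential variables of rate one. The weight $L(\gamma)$ of an up-right lattice path is the sum of $X_v$ over its vertices. Let $L_n$ be the largest weight of such a path from $(0,0)$ to $(n,n)$, and let $\Gamma_n$ be the almost surely unique maximizer. Fix $\delta\in(0,4)$ and put
\[
t=4-\delta,\qquad \cL_\delta=\{L_n\le tn\},\qquad \kappa=\kappa(t)=\frac{(4-t)^2}{16t},\qquad r=\sqrt{1-\frac{t^2}{16}}.
\]
We write $\hP$ and $\hE$ for probability and expectation given $\cL_\delta$.

Scale the lattice by $1/n$ and use the coordinates $s=x+y$, $w=y-x$. An up-right curve from $(0,0)$ to $(1,1)$ becomes the graph $w=\gamma(s)$ of a $1$-Lipschitz function on $[0,2]$ that vanishes at both ends. Let $\cC$ be the compact space of these functions, with the uniform norm, and let $\bar\gamma(s)$ be the point $(x,y)$ of the curve at time $s$. We regard lattice paths from $(0,0)$ to $(n,n)$ as elements of $\cC$.

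We next describe the limit. For $\zeta$ in the upper half-plane $\HH$ let
\[
z=\frac12+\frac rt\Big(\zeta-\frac1\zeta\Big),\qquad R=\frac r2\Big(\zeta+\frac1\zeta\Big),\qquad\text{so that}\quad 1-R^2=\frac{t^2}{4}z(1-z).
\]
Then $z\in\HH$ and $R\notin(-\infty,-r]\cup[r,\infty)$. For real parameters $x,y,g$ define, with principal logarithms,
\begin{align*}
\cA(\zeta)&=(g-\tfrac t2)z-(x-\tfrac12)\log z+(y-\tfrac12)\log(1-z)-R+\tfrac12\log\tfrac{1+R}{1-R},\\
P(\zeta)&=(g-\tfrac t2)z(1-z)-(x-\tfrac12)(1-z)-(y-\tfrac12)z+(z-\tfrac12)R.
\end{align*}
These are related by $d\cA=P\,dz/(z(1-z))$.

\begin{definition}
The \emph{lens} $\cD$ is the set of $(x,y)\in(0,1)^2$ for which the equations
\begin{equation}\label{e:lens}
P(\zeta)=0,\qquad \Im\cA(\zeta)=0
\end{equation}
have a solution $(g,\zeta)\in(0,t)\times\HH$. For such a point, integrating along a path in $\HH$, set
\begin{equation}\label{e:Phi}
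\Phi(x,y)=\frac1{\pi\kappa}\Im\int_{-1}^{\zeta}z\,d\cA .
\end{equation}
\end{definition}

\begin{proposition}\label{p:fol}
The lens is open, the solution of \eqref{e:lens} is unique, and $\Phi:\cD\to(0,1)$ is real analytic. It extends continuously to $[0,1]^2\setminus\{(0,0),(1,1)\}$, with values in $\{0,1\}$ off $\cD$. For each $u\in(0,1)$ the level set $\{\Phi=u\}$ is an increasing analytic curve $\gamma^u\in\cC$ joining $(0,0)$ to $(1,1)$.
\end{proposition}

\begin{maintheorem}\label{t:main}
For every $\delta\in(0,4)$, conditionally on $\cL_\delta$,
\[
\big(\Gamma_n,\ n(tn-L_n)\big)\Longrightarrow(\gamma^U,\ \mathsf E)\qquad\text{in }\cC\times\R,
\]
where $U$ is uniform on $(0,1)$ and $\mathsf E$ is an independent exponential variable of rate $\kappa$.
\end{maintheorem}

The law of the midpoint is elementary, and it gives a quantitative form of the main theorem of \cite{BGS}.

\begin{corollary}\label{c:mid}
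Conditionally on $\cL_\delta$, the midpoint displacement $\Gamma_n(1)$ converges in law to the density
\[
f(w)=\frac{\omega-\arctan\omega}{2\pi\kappa},\qquad \omega=\frac4t\sqrt{r^2-w^2},\qquad |w|\le r .
\]
Hence, with the supremum taken over increasing functions $\varphi:[0,1]\to[0,1]$,
\[
\limsup_{n\to\infty}\ \sup_\varphi\ \hP\big(|y-n\varphi(x/n)|\le\e n\text{ at every vertex }(x,y)\text{ of }\Gamma_n\big)\le4f(0)\,\e .
\]
\end{corollary}

As $\delta\to0$ the half-width $r$ is asymptotic to $\sqrt{\delta/2}$. As $\delta\to4$ the density $f$ tends to the semicircle density on $[-1,1]$.

\subsection{Background, previous works and our contributions}
Johansson \cite{Jo} showed that the upper tail of $L_n$ decays at speed $n$ and the lower tail at speed $n^2$. We need the lower tail rate, which was computed in \cite{VMB}. Its short derivation is recalled in Section \ref{s:resp}.

\begin{theorem}[\cite{Jo,VMB}]\label{t:rate}
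For $t\in(0,4)$, $\lim_n n^{-2}\log\P(L_n\le tn)=-I(t)$, where $I(t)=\int_t^4\kappa(\theta)\,d\theta$.
\end{theorem}

In the upper tail the polymer is now well understood. Its fluctuations are diffusive \cite{BG}, and in the directed landscape it converges to a Brownian bridge \cite{Liu,GHZ}. In the lower tail, \cite{BGS} proves delocalization and shows that $n(tn-L_n)$ is tight. We know of no earlier identification of a limit law for the polymer in this regime, even at a single time. From \cite{BGS} we take the idea of resampling the weights on one anti-diagonal.

The closest analogue of Theorem \ref{t:main} is due to Ma\'slanka and \'Sniady \cite{MS}. They proved that the sliding path of a uniform square Young tableau converges to a random member of a one-parameter family of curves, governed by the semicircle law. Through Stanley's transfer map \cite{St}, their model is formally the endpoint $\delta=4$ of ours. We do not use their result.

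Speed $n^2$ deviations of the totally asymmetric simple exclusion process (TASEP) were studied by Olla and Tsai \cite{OT}, who obtained non-matching bounds. The Bethe ansatz solution for the current on a ring is due to Derrida and Lebowitz \cite{DL}; see also \cite{TX}. De Gier, Kenyon and Watson \cite{dGKW} gave a rigorous treatment of the closely related five-vertex model. The function $\sigma$ of Section \ref{s:cost} is the TASEP counterpart of their surface tension. We found $\cA$ by the tangent plane method of Kenyon and Prause \cite{KP}, and we verify its properties directly. Building a rare event from independent boxes is standard in this area; compare \cite{BGS2}.

What is new here is the passage from these large deviation computations to the law of a single path. Our proof uses exact solvability. It does not give a scaling limit for the general weights or the higher dimensions that are also treated in \cite{BGS}.

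\subsection{Outline of the Proof}
Let $\mu^*$ be the law of $\gamma^U$. Define the \emph{slack} of a lattice path by
\[
\Delta(\gamma)=n\big(e^{tn-L(\gamma)}-1\big).
\]
Thus $\cL_\delta$ is the event that all slacks are nonnegative, and a bounded slack is $n(tn-L(\gamma))+o(1)$. The proof has two parts.

\subsubsection{Response to a small bonus}
Call $\ell:\cC\to\R$ \emph{additive} if it is a finite sum $\sum_ih_i(\gamma(s_i))$ with $h_i$ continuous and $s_i\in(0,2)$. Tested against additive functions, the paths of bounded slack look like a Poisson process of intensity $\kappa\mu^*\otimes\mathrm{Leb}$.

\begin{theorem}\label{t:resp}
If functions $\ell_n\ge0$ on $\cC$ converge uniformly to an additive function $\ell$, then
\[
\hP\big(\Delta(\gamma)\ge\ell_n(\gamma)\text{ for all lattice paths }\gamma\big)\longrightarrow e^{-\kappa\mu^*(\ell)}.
\]
\end{theorem}

Give each path a bonus $\e n\ell(\gamma)$. The log-probability that no path exceeds $tn$ is concave in $\e$. Its value at $\e=0$ is known from Theorem \ref{t:rate}. We bound it from below by an explicit differentiable function that has the same value at $0$. Concavity then determines the slope at every smaller scale, including the scale $\e=n^{-2}$ of Theorem \ref{t:resp}.

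\subsubsection{The velocity is deterministic}
Theorem \ref{t:resp} gives the one-time marginals of the polymer, but these do not determine its law. Given all weights off one anti-diagonal, the polymer is a random choice among the best paths through the vertices of that anti-diagonal, and these paths do not cross. We show that their velocities, averaged over any macroscopic window, are deterministic. The non-crossing property then makes the velocity itself deterministic.

\begin{theorem}\label{t:vel}
Let $\mu$ be a subsequential limit of the laws of $\Gamma_n$ under $\hP$.
\begin{enumerate}
\item[(i)] For every $s\in(0,2)$, $\gamma(s)$ has the same law under $\mu$ as under $\mu^*$.
\item[(ii)] For $\mu$-almost every $\gamma$ and almost every $s$, the point $\bar\gamma(s)$ lies in $\cD$ and $\frac{d}{ds}\Phi(\bar\gamma(s))=0$.
\item[(iii)] Along the same subsequence, the law of $(\Gamma_n,\Delta(\Gamma_n))$ tends to $\mu\otimes\mathrm{Exp}(\kappa)$.
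\end{enumerate}
\end{theorem}

The main theorem follows at once.

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\cC$ is compact, it suffices by (iii) to show $\mu=\mu^*$. Take $\gamma$ as in (ii). The function $\phi(s)=\Phi(\bar\gamma(s))$ is continuous on $(0,2)$. On the nonempty open set $\{0<\phi<1\}$ it is locally Lipschitz with derivative zero almost everywhere, so it is constant on each component. By continuity such a component has no endpoint in $(0,2)$. Hence $\gamma=\gamma^u$ with $u=\phi(1)$, and $u$ is uniform by (i).
\end{proof}

\subsection{Organization of the paper}
Section \ref{s:cost} bounds from below the probability that all paths respect a given barrier. Section \ref{s:curves} constructs the optimal barrier and proves Proposition \ref{p:fol} and Corollary \ref{c:mid}. Theorems \ref{t:resp} and \ref{t:vel} are proved in Sections \ref{s:resp} and \ref{s:vel}.

\section{The cost of a barrier}\label{s:cost}

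We use Pr\'ekopa's theorem \cite{Pr} in the following form. If $X$ is a finite vector of independent exponentials and $K$ is a closed convex set of pairs $(X,a)$, with $a$ finite-dimensional, then $a\mapsto\P((X,a)\in K)$ is log-concave.

\subsection{The cost function}
For $z\in\HH$ let $\eta=\Im z$, $\beta=\arg z$ and $\alpha=-\arg(1-z)$. These are the height and the base angles of the triangle with vertices $0,1,z$, so $1/\eta=\cot\alpha+\cot\beta$. Put
\begin{equation}\label{e:pq}
p=\frac\beta\eta,\qquad q=\frac\alpha\eta,\qquad J_1=\frac{\eta-\alpha\Re(1-z)}\pi,\qquad J_2=\frac{\eta-\beta\Re z}\pi .
\end{equation}
These extend continuously to $z\in(0,1)$, where $(p,q)=(\frac1z,\frac1{1-z})$ and $J=(J_1,J_2)=0$. With $\rho=p/(p+q)$ and $\psi=\alpha+\beta\in[0,\pi)$ we have $\beta=\rho\psi$ and
\[
p+q=\psi\cot(\rho\psi)+\psi\cot((1-\rho)\psi).
\]
For fixed $\rho$ this decreases strictly in $\psi$ from $1/(\rho(1-\rho))$ to $0$. So $z\mapsto(p,q)$ is a homeomorphism from $\HH\cup(0,1)$ onto $\{p,q>0:\frac1p+\frac1q\ge1\}$. We regard $J$ as a continuous function on $(0,\infty)^2$, equal to zero where $\frac1p+\frac1q\le1$.

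\begin{lemma}\label{l:sigma}
There is a convex $C^1$ function $\sigma\ge0$ on $(0,\infty)^2$ that vanishes where $\frac1p+\frac1q\le1$ and satisfies $\nabla\sigma=-J$. Both components of $J$ are positive where $\frac1p+\frac1q>1$. The function $\sigma$ is Lipschitz on $[c,\infty)^2$ for each $c>0$, and $\sigma(\lambda W)\le\sigma(W)+\log(1/\lambda)$ for $0<\lambda\le1$.
\end{lemma}

\begin{proof}
We have $\pi J=\eta\,(1-\alpha\cot\alpha,\,1-\beta\cot\beta)$, which has positive components. Also $pJ_1+qJ_2=(\alpha+\beta-\alpha\beta/\eta)/\pi\le1$. This gives the last sentence once $\sigma$ is constructed.

Put $A=\frac1z-p$ and $B=\frac1{1-z}-q$. Differentiating \eqref{e:pq} gives
\[
\eta\,dp=\Im(A\,dz),\quad \eta\,dq=\Im(B\,dz),\quad \pi\,dJ_1=-\eta\Re(B\,dz),\quad \pi\,dJ_2=\eta\Re(A\,dz).
\]
Therefore, as bilinear forms,
\[
-\pi\,(dJ_1\otimes dp+dJ_2\otimes dq)=\Im(A\bar B)\,|dz|^2 .
\]
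Here $\eta\Re A=\sin\beta\cos\beta-\beta<0$ and likewise $\Re B<0$, while $\Im A<0<\Im B$. So $\Im(A\bar B)>0$. It follows that $z\mapsto(p,q)$ is a local diffeomorphism on $\HH$, and that the Jacobian matrix of $-J$ in $(p,q)$ is symmetric and positive definite there.

The form $J_1\,dp+J_2\,dq$ is thus closed off the hyperbola $\frac1p+\frac1q=1$. It is continuous and vanishes on the hyperbola, so by Stokes' theorem it integrates to zero around every rectangle. This defines $\sigma$. It is convex because it is $C^1$ and locally convex off the hyperbola, which each line meets at most twice.
\end{proof}

For a vector field $W$ and $\gamma\in\cC$ write $\int_\gamma W=\int_0^2W(\bar\gamma(s))\cdot\dot{\bar\gamma}(s)\,ds$. The goal of this section is the following bound.

\begin{proposition}\label{p:barrier}
If $W:[0,1]^2\to(0,\infty)^2$ is continuous, then
\[
\liminf_{n\to\infty}\frac1{n^2}\log\P\Big(L(\gamma)\le n\int_\gamma W\text{ for all lattice paths }\gamma\Big)\ge-\int_{[0,1]^2}\sigma(W).
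\]
\end{proposition}

It rests on the case of a constant field.

\begin{lemma}\label{l:box}
For all $p,q,\e>0$ there is $\tau<\infty$ such that the following holds for every $m\ge1$. With probability at least $e^{-(\sigma(p,q)+\e)m^2}$, every up-right path in a given $m\times m$ box, from a vertex $v$ to a vertex $v'$, has weight at most $(p,q)\cdot(v'-v)+\tau$.
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{p:barrier}]
Cut the unit square into $K^2$ equal cells, and let $W_Q$ be the value of $W$ at the centre of the cell $Q$. Cover $\{0,\dots,n\}^2$ by $K^2$ corresponding disjoint boxes of side $m=\lceil(n+1)/K\rceil$. In the box of $Q$, impose the event of Lemma \ref{l:box} for the vector $(1-\e)W_Q$. These events are independent. A path visits at most $2K$ boxes, each in one segment. So on the intersection of the events, for large $n$,
\[
L(\gamma)\le(1-\e)n\int_\gamma W+2n\,o_K+2K\tau ,
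\]
where $o_K\to0$ as $K\to\infty$, by uniform continuity, and $\tau$ does not depend on $n$. Since $\int_\gamma W$ is bounded below, the right side is at most $n\int_\gamma W$ if first $K$ and then $n$ are large. The liminf is therefore at least $-K^{-2}\sum_Q\sigma((1-\e)W_Q)-\e$. Let $K\to\infty$ and then $\e\to0$.
\end{proof}

\subsection{TASEP on a ring}
Fix a rational $\rho\in(0,1)$. Consider TASEP with $N=\rho M\ge2$ particles on a ring of $M$ sites, and let $Y_T$ be the total number of jumps up to time $T$. The limit $\Lambda_M(h)=\lim_TT^{-1}\log\E e^{hY_T}$ is the Perron--Frobenius eigenvalue of the operator
\[
\mathcal G\chi(\mathbf x)=\sum_{i:\,x_{i+1}>x_i+1}\big(e^h\chi(\mathbf x+e_i)-\chi(\mathbf x)\big).
\]
Here $x_1<\dots<x_N<x_{N+1}:=x_1+M$, and $\chi$ is invariant under $\mathbf x\mapsto(x_2,\dots,x_N,x_1+M)$. This eigenvalue is simple, so $\Lambda_M$ is real analytic on $\R$. It is also convex and increasing. The next lemma is the computation of \cite{DL}, in the form we need.

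\begin{lemma}\label{l:ring}
For $h>0$, $\Lambda_M(h)/M$ converges to a smooth function $\lambda(h)$ with $\lambda'$ strictly increasing. If $p/(p+q)=\rho$ and $\frac1p+\frac1q>1$, then there is $h>0$ with
\[
\lambda'(h)=\frac1{p+q},\qquad h-(p+q)\lambda(h)=\sigma(p,q).
\]
\end{lemma}

\begin{proof}
Let $\mathsf f(Z)=\rho\log(Z-1)+(1-\rho)\log Z$ and $c_0=\rho\log\rho+(1-\rho)\log(1-\rho)$. This Schwarz--Christoffel map sends $\mathbb C\setminus(-\infty,1]$ conformally onto the strip $\{|\Im|<\pi\}$ slit along $\{\Im=\pm\pi\rho,\ \Re\le c_0\}$. For real $c$ and $1\le j\le N$ put
\[
\theta_j=\frac{\pi(2j-N-1)}M,\qquad Z_j=\mathsf f^{-1}(c+i\theta_j),\qquad a_j=1-\frac1{Z_j},\qquad h=h_M(c)=\frac1N\sum_j\log Z_j .
\]
Since $|\theta_j|<\pi\rho$, these are analytic in $c\in\R$. The set $\{Z_j\}$ is invariant under conjugation, so $h$ is real.

\emph{The eigenvector.} For $\mathbf x\in\Z^N$ let $D(\mathbf x)=\det(Z_j^{x_i}a_j^{\,i})_{i,j}$. Expanding the determinant gives
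\[
\sum_{i=1}^N\big(D(\mathbf x+e_i)-D(\mathbf x)\big)=\sum_j(Z_j-1)\,D(\mathbf x).
\]
If $i<N$ and $x_{i+1}=x_i+1$, the $i$th term on the left is a determinant with two equal rows, so it vanishes. The definitions give $Z_j^Ma_j^N=(-1)^{N-1}e^{Mc}$. Summing $\mathsf f(Z_j)$ over $j$ gives $\prod_ja_j=e^{M(c-h)}$. Together these imply $D(x_2,\dots,x_N,x_1+M)=e^{Mh}D(\mathbf x)$. In particular the term $i=N$ also vanishes when $x_{N+1}=x_N+1$. Hence $\chi=e^{-h\sum x_i}D$ has the required invariance, and $\mathcal G\chi=\sum_j(Z_j-1)\chi$.

As $c\to\infty$, $\chi$ tends to $\det(e^{i\theta_jx_i})$, which is a nonzero constant times $\prod_{i<k}\sin(\pi(x_k-x_i)/M)>0$. So for large $c$ the real part of a multiple of $\chi$ is a positive eigenvector. This proves
\[
\Lambda_M(h_M(c))=\sum_j(Z_j-1)
\]
for large $c$, and hence for all real $c$ by analyticity.

\emph{The limit.} For $c>c_0$ let $z=\mathsf f^{-1}(c+i\pi\rho)\in\HH$. The condition $\Im\mathsf f(z)=\pi\rho$ reads $\rho\alpha=(1-\rho)\beta$. So as $c$ increases from $c_0$, the point $z$ traces the curve $p/(p+q)=\rho$ from $1-\rho$ to $\infty$. With $Z=\mathsf f^{-1}(c+i\theta)$, the Riemann sums $h_M(c)$ and $\Lambda_M(h_M(c))/M$ converge to
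\[
h=\frac1{2\pi\rho}\int_{-\pi\rho}^{\pi\rho}\log Z\,d\theta,\qquad \lambda=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}(Z-1)\,d\theta .
\]
Substituting $i\,d\theta=\mathsf f'(Z)\,dZ$ gives
\[
\lambda=\frac{\eta-(1-\rho)\beta}\pi=\rho J_1+(1-\rho)J_2 .
\]
Since $\partial_c=-i\partial_\theta$ on the integrands, $dh/dc=\beta/(\pi\rho)=(\alpha+\beta)/\pi$ and $d\lambda/dc=\eta/\pi$. Thus $d\lambda/dh=1/(p+q)$, which is strictly increasing.

As $c\downarrow c_0$ the contour closes to a loop around $1$, inside which $\mathsf f'(Z)\log Z$ is holomorphic. So $h\to0$, and also $\lambda\to0$. Hence $h$ increases from $0$ to $\infty$, and monotonicity of $\Lambda_M$ gives convergence at every $h>0$. Finally, along the curve,
\[
d\big(h-(p+q)\lambda\big)=-\lambda\,d(p+q)=d\sigma,
\]
and both functions vanish at $c=c_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:box}]
Decreasing $p$ and $q$ shrinks the event. By continuity of $\sigma$ we may therefore assume that $\frac1p+\frac1q>1$ and that $\rho=p/(p+q)$ is rational. Write $\sigma=\sigma(p,q)$ and $T=(p+q)k$.

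\emph{Step 1: a large current.} Let $h$ be given by Lemma \ref{l:ring}, and take $h'$ slightly larger. By convexity, $\Lambda_M'(h')/M\to\lambda'(h')>1/(p+q)$. By the G\"artner--Ellis theorem \cite{DeZ}, $Y_T/T$ satisfies a large deviation principle whose rate at $\Lambda_M'(h')$ is $h'\Lambda_M'(h')-\Lambda_M(h')$. Hence, for large $M$ and then large $k$,
\begin{equation}\label{e:current}
\P\big(Y_T\ge M(k+M)\big)\ge e^{-(\sigma+\e/2)kM}.
\end{equation}

\emph{Step 2: a barrier on a torus.} Recall Rost's coupling. Put independent exponential weights on the cylinder $\Z^2/\Z(M-N,-N)$, and fix a down-right staircase that winds once around it. Set $F=0$ below the staircase and $F(v)=X_v+\max(F(v-e_1),F(v-e_2))$ above it. The boundary of $\{F\le T\}$, with vertical steps read as particles, evolves in $T$ as TASEP on the ring. The cells added on each of the $M$ diagonals of the cylinder are the jumps across one bond.

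Let $V$ consist of the first $k$ cells above the staircase on each diagonal. The numbers of jumps across two bonds differ by at most $M$, so the event in \eqref{e:current} implies that $F\le T$ on $V$. The set $V$ is a fundamental domain for the lattice $\mathbb L$ generated by $(M-N,-N)$ and $(k,k)$. The linear function $F_0(v)=(p,q)\cdot v$ takes the values $0$ and $T$ on these generators. Discard everything outside $V$, and extend $X$ and $F-F_0$ from $V$ to $\Z^2$ by $\mathbb L$-periodicity. If $F\le T$ on $V$, then the extension satisfies $F\le0$ below the staircase. Therefore
\begin{equation}\label{e:super}
X_v\le F(v)-F(v-e_i)\qquad\text{for all }v\in\Z^2,\ i=1,2.
\end{equation}

\emph{Step 3: making the barrier linear.} For a deterministic function $\tilde F$ with $\tilde F-F_0$ periodic, let $\Theta(\tilde F)$ be the probability that, in the periodic environment, every up-right path $v_0,\dots,v_l$ satisfies
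\[
X_{v_1}+\dots+X_{v_l}\le\tilde F(v_l)-\tilde F(v_0)+\tau .
\]
Round $F$ down to a multiple of $\tau$ on $V$, and extend as before. By \eqref{e:super}, the rounded function satisfies all these inequalities. It is nondecreasing on each diagonal of $V$, so there are at most $\binom{k+\lfloor T/\tau\rfloor}{k}^M$ possibilities for it. This is at most $e^{\e kM/2}$ if $\tau$ is large in terms of $p+q$ and $\e$ only. So some deterministic $\tilde F$ has $\Theta(\tilde F)\ge e^{-(\sigma+\e)kM}$.

By Pr\'ekopa's theorem $\Theta$ is log-concave. It is unchanged by translating $\tilde F$ or adding a constant to it. The average of $\tilde F(\cdot+v)$ over $v\in V$ is $F_0$ plus a constant. Hence $\Theta(F_0)\ge e^{-(\sigma+\e)kM}$.

\emph{Step 4: back to a box.} For fixed $m$, the torus $\Z^2/\mathbb L$ contains $(1-o(1))kM/m^2$ disjoint $m\times m$ boxes as $M,k\to\infty$. The event defining $\Theta(F_0)$ implies the event of the lemma in each of them, with $\tau+p$ in place of $\tau$; to see this, extend a path by one step to the left of its start. The boxes are independent, and the lemma follows on letting $k$ and then $M$ tend to infinity.
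\end{proof}

\section{The limit curves}\label{s:curves}

In this section we construct the barrier $G$ to which Proposition \ref{p:barrier} will be applied. The limit curves are the flow lines of $J(\nabla G)$. By \emph{the corners} we mean $(0,0)$ and $(1,1)$.

\begin{proposition}\label{p:G}
There are $C^1$ functions $G$ and $\Phi$ on $(0,1)^2$ with the following properties.
\begin{enumerate}
\item[(a)] $0<G<t$, and $G$ tends to $0$ at $(0,0)$ and to $t$ at $(1,1)$. Both components of $\nabla G$ are bounded below by a positive constant outside any neighbourhood of the corners.
\item[(b)] $\kappa\nabla\Phi=(-J_2,J_1)$, where $J=J(\nabla G)$. Away from the corners, $\Phi$ extends continuously to the boundary, with value $0$ on the bottom and right sides and value $1$ on the left and top sides.
\item[(c)] $\cD=\{0<\Phi<1\}=\{J\ne0\}$. On $\cD$ the solution $(g,\zeta)$ of \eqref{e:lens} is unique and real analytic, $G=g$, $\nabla G=(p,q)(z)$, and $\Phi$ is given by \eqref{e:Phi}.
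\end{enumerate}
\end{proposition}

The proof needs some information on the roots of $P$.

\subsection{The roots of $P$}
Let $(x,y,g)\in\mathcal O:=(0,1)^2\times(0,t)$. Then $\zeta^2P$ is a real quartic, with leading coefficient $(t-g)r^2/t^2$ and constant coefficient $-gr^2/t^2$. On each of the half-lines $\zeta<0$ and $\zeta>0$, the variable $z$ increases from $-\infty$ to $\infty$. The four real points where $z\in\{0,1\}$ have $R=\operatorname{sgn}\zeta$, and from left to right $P$ takes the values $1-x,\,-y,\,-x,\,1-y$ at them. Together with $\zeta=0$ they cut the real line into six open arcs:
\[
\begin{array}{c|ccc|ccc}
 &\multicolumn{3}{c|}{\zeta<0}&\multicolumn{3}{c}{\zeta>0}\\
\text{arc}&I_1&I_2&I_3&I_4&I_5&I_6\\ \hline
z&z<0&0<z<1&z>1&z<0&0<z<1&z>1\\
\text{sign of $P$ at the ends}&+,+&+,-&-,-&-,-&-,+&+,+\\
\Im\cA&\pi(1-x)&0&-\pi y&-\pi x&0&\pi(1-y)
\end{array}
\]
The last row lists boundary values from $\HH$. To check it, note that $|R|<1$ on $I_2\cup I_5$, that $|R|>1$ on the other arcs, and that $\Im R$ has the sign of $|\zeta|-1$.

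Counted with multiplicity, the arcs $I_2$ and $I_5$ each contain an odd number of roots, and the others an even number. So either $P$ has exactly one root in $\HH$, which is simple, or exactly one arc contains at least two roots. Call a root \emph{marked} if it lies in $\HH$ or in such an arc. Let $H(x,y,g)$ be the value of $\Im\cA$ at a marked root.

The map
\begin{equation}\label{e:sym}
(x,y,g,\zeta)\mapsto(1-x,\,1-y,\,t-g,\,-1/\zeta)
\end{equation}
fixes $z$ and changes the signs of $R$, $P$, $\cA$ and $H$. It reduces the behaviour near $\zeta=\infty$ to that near $\zeta=0$. Near $\zeta=0$ the variable $z$ is large, and $R=-\frac t2(z-\frac12)-\frac{r^2}{t(z-1/2)}+O(z^{-3})$. Since $\frac t8-\frac12+\frac{r^2}t=\kappa$, we obtain
\begin{equation}\label{e:inf}
\frac{d\cA}{dz}=g-\frac xz-\frac y{1-z}+E(z),\qquad E(z)=\frac\kappa{z^2}+O(z^{-3}).
\end{equation}
Here $E$ is a convergent real power series in $1/z$ that does not depend on $x,y,g$. Integrating, and fixing the constant on $I_4$, gives
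\begin{equation}\label{e:inf2}
\Im\cA=g\eta-x\beta-y\alpha-\Im(\kappa/z)+O(|z|^{-2}).
\end{equation}
At a root of $P$ near $\zeta=0$, \eqref{e:inf} gives the first of the following estimates. It implies $g\eta=O(1/|z|)$, and so the second:
\begin{equation}\label{e:inf3}
gz=x-y+O(1/|z|),\qquad \Im\cA=-x\beta-y\alpha+O(1/|z|).
\end{equation}
Note also that $\alpha+\beta\to\pi$ as $z\to\infty$.

\begin{lemma}\label{l:H}
The function $H$ is continuous on $\mathcal O$ and nondecreasing in $g$. It tends to $-\pi\min(x,y)$ as $g\downarrow0$, and to $\pi\min(1-x,1-y)$ as $g\uparrow t$. Where the marked root lies in $\HH$, $H$ is real analytic with gradient $(-\beta,-\alpha,\eta)$.
\end{lemma}

\begin{proof}
The endpoints of the arcs are never roots, so a limit of marked roots is marked. This gives continuity. A root in $\HH$ is simple and is a critical point of $\cA$. So the gradient of $H$ is that of $\Im\cA$ at fixed $\zeta$, as stated. For fixed $(x,y)$, it follows that $\partial_gH>0$ whenever $H$ is not one of the five values in the table. A continuous function with this property is nondecreasing.

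As $g\downarrow0$, some root in the closed upper half-plane tends to $0$. It lies in $\HH\cup I_3\cup I_4$, so it is marked. By \eqref{e:inf3}, $\beta\to\pi$ if $x<y$, and $\alpha\to\pi$ if $x>y$. In all cases $H\to-\pi\min(x,y)$. The limit at $t$ follows from \eqref{e:sym}.
\end{proof}

Let $\cB(\zeta)=\frac1{\pi\kappa}\int_{-1}^\zeta z\,d\cA$. Note that $-1\in I_2$ and $1\in I_5$.

\begin{lemma}\label{l:B}
Let $(x_k,y_k,g_k)$ be bounded, and let $\zeta_k\in\HH\cup I_2\cup I_5$ converge to $\zeta\in\R\setminus\{0\}$. If $\Im\cA(\zeta_k)=0$ at these parameters, then $\Im\cB(\zeta_k)\to\mathbf 1_{\zeta>0}$.
\end{lemma}

\begin{proof}
The differentials $z\,d\cA$ and $(z-1)\,d\cA$ are real on the real line. The first is regular where $z=0$, and the second where $z=1$. So $\Im\cB$ has continuous, constant boundary values on each of the intervals $I_1\cup I_2$ and $I_4\cup I_5$, the common endpoint included. The same holds for $\Im(\cB-\cA/(\pi\kappa))$ on $I_2\cup I_3$ and on $I_5\cup I_6$. All these functions are affine in $(x,y,g)$, so the continuity is uniform for bounded parameters. It remains to find the constants.

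On the negative half-line both constants are $0$, because the integral starts at $-1$. In particular $\Im\cB=-y/\kappa$ on $I_3$. By \eqref{e:inf}, the coefficient of $dz/z$ in $z\,d\cA$ near $\zeta=0$ is $y+\kappa$. In passing from $I_3$ to $I_4$, $\arg z$ increases by $\pi$. So $\Im\cB=1$ on $I_4$, and both constants on the positive half-line are $1$.
\end{proof}

\subsection{Construction of $G$ and $\Phi$}
\begin{proof}[Proof of Proposition \ref{p:G}]
Define $G(x,y)=\min\{g:H(x,y,g)\ge0\}$. By Lemma \ref{l:H}, it lies in $(0,t)$.

\emph{Step 1: the interior.} Fix a closed square $Q\subset(0,1)^2$, and let $2\e_0$ be the minimum over $Q$ of $\pi\min(x,y,1-x,1-y)$. For $0<|\e|\le\e_0$, the value $-\e$ does not occur in the table. So on $Q$ the equation $H=-\e$ has a unique solution $g=G_\e(x,y)$, at which the marked root lies in $\HH$. By the implicit function theorem, $G_\e$ is analytic and $\nabla G_\e=(p,q)(z)$. Let $\Phi_\e$ be the value of $\Im\cB$ at this root. The root is a critical point of $\cB$, and at fixed $\zeta$ the gradient of $\pi\kappa\Im\cB$ in $(x,y,g)$ is $(-\eta,\ \eta-\alpha,\ \eta\Re z)$. By the chain rule, $\kappa\nabla\Phi_\e=(-J_2,J_1)(z)$.

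As $\e\downarrow0$, $G_\e$ increases to $G$. Let $\mathcal K$ be the closure of the union of the graphs of $G_\e$ over $Q$, for $0<\e\le\e_0$. It lies between the graphs of $G_{\e_0}$ and $G_{-\e_0}$, so it is a compact subset of $\mathcal O$. On $\mathcal K$, the polynomial has exactly one root that is either in $\HH$ or real and multiple. This root is marked and depends continuously on the point of $\mathcal K$. Since $|H|\le\e_0$ on $\mathcal K$, it lies in $\HH\cup I_2\cup I_5$. Thus $(p,q)$, $J$ and $\Im\cB$, evaluated at this root, are continuous on $\mathcal K$.

Let $\zeta(x,y)$ be this root at $g=G(x,y)$, and define $\Phi=\Im\cB(\zeta(x,y))$. Then $G_\e\to G$ and $\Phi_\e\to\Phi$ pointwise, and the gradients converge pointwise and boundedly. So $G$ and $\Phi$ are Lipschitz on $Q$, with
\begin{equation}\label{e:grad}
\nabla G=(p,q)(z),\qquad\kappa\nabla\Phi=(-J_2,J_1)(z)
\end{equation}
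almost everywhere. Since $G$ is continuous, so is $\zeta(x,y)$. Hence $G$ and $\Phi$ are $C^1$ and \eqref{e:grad} holds everywhere.

If \eqref{e:lens} has a solution $(g,\zeta)$, then $H=0$ and $\partial_gH>0$ there, so $g=G(x,y)$. Thus $\cD=\{\zeta(x,y)\in\HH\}=\{J\neq0\}$, and on $\cD$ the solution is unique and analytic. Off $\cD$ we have $\Phi\in\{0,1\}$, by Lemma \ref{l:B}.

\emph{Step 2: the corners.} Suppose $\zeta(x,y)\to0$ along a sequence. Then eventually $\zeta(x,y)\in\HH$, since $z$ is bounded on $I_2\cup I_5$. We have $|\Im E(z)|\le C\eta|z|^{-3}$, so the imaginary part of \eqref{e:inf} gives $x-y=O(1/|z|)$. As $\Im\cA=0$, \eqref{e:inf3} gives $\min(x,y)\to0$. So $(x,y)\to(0,0)$. By \eqref{e:sym}, $\zeta(x,y)\to\infty$ forces $(x,y)\to(1,1)$. Hence $z$ is bounded away from the corners. Since $p\ge1/|z|$ and $q\ge1/|1-z|$, the lower bound in (a) follows.

Next take $x=y=0$ and $g>0$ small. By \eqref{e:inf}, $P$ has a root near $\zeta=0$ with $z\sim i\sqrt{\kappa/g}$. By \eqref{e:inf2}, $\Im\cA\sim2\sqrt{\kappa g}>0$ at this root. The root persists for $(x,y)$ near the origin, so there $H(x,y,g)>0$ and $G<g$. Thus $G\to0$ at $(0,0)$. By \eqref{e:sym}, $H(x,y,t-g)<0$ near $(1,1)$, so $G\to t$ there. This proves (a).

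\emph{Step 3: the sides.} Let $(x_k,y_k)$ tend to a boundary point other than the corners. Pass to a subsequence on which $g_k=G(x_k,y_k)$ converges and $\zeta(x_k,y_k)\to\zeta$. By Step 2, $\zeta\notin\{0,\infty\}$. We claim that $\zeta$ is real.

Suppose not. The limiting quartic is not identically zero. So by continuity of roots there is $c>0$ such that, for large $k$ and all $g\in[g_k-c,g_k+c]$, the polynomial at $(x_k,y_k,g)$ has a root with $\eta>c$. This interval contains neither $0$ nor $t$. Indeed, at these two values $\zeta^2P$ still has roots in $I_2$ and $I_5$, and it either vanishes at $0$ or has degree at most three, so all its roots are real. By Lemma \ref{l:H}, $H\le-c^2$ at $g_k-c$ and $H\ge c^2$ at $g_k+c$. The limits in that lemma then give $\pi\min(x_k,y_k,1-x_k,1-y_k)\ge c^2$, a contradiction.

By Lemma \ref{l:B}, every limit point of $\Phi$ on the boundary, corners excepted, is $0$ or $1$. Each compact arc of this part of the boundary has thin connected neighbourhoods in the square. So $\Phi$ has a single limit along each of the two boundary components.

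\emph{Step 4: the main anti-diagonal.} If $x+y=1$ and $g=t/2$, then $P=(z-\frac12)(R-w)$. For $|w|<r$ this has a root in $\HH$ on the unit circle, with
\begin{equation}\label{e:midz}
R=w,\qquad z=\frac12+\frac{2i}t\sqrt{r^2-w^2}.
\end{equation}
There $\alpha=\beta$ and $\Im\cA=0$, so these points lie in $\cD$. As $w\to\pm r$ the root tends to $\pm1$. By Lemma \ref{l:B}, $\Phi\to1$ as $w\uparrow r$ and $\Phi\to0$ as $w\downarrow-r$.

By \eqref{e:grad}, $\Phi$ is nondecreasing in $w$ on every anti-diagonal. So the two boundary values are as stated in (b), and $0\le\Phi\le1$. Since $\Phi$ is strictly increasing in $w$ on the open set $\cD$, we get $\cD=\{0<\Phi<1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fol} and Corollary \ref{c:mid}]
On each anti-diagonal, $\Phi$ rises continuously from $0$ to $1$, with $\partial_w\Phi=(J_1+J_2)/(2\kappa)>0$ on $\cD$. So for $u\in(0,1)$ there is a unique $w=\gamma^u(s)$ with $\Phi=u$. It is analytic in $s$, and by (b) the curve has velocity
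\begin{equation}\label{e:velocity}
\dot{\bar\gamma}^u=\frac{J}{J_1+J_2},
\end{equation}
whose components are positive. With Proposition \ref{p:G}, this proves Proposition \ref{p:fol}.

It also shows that the restriction of $\Phi$ to the anti-diagonal $x+y=s$ is the distribution function of $\gamma^U(s)$. For $s=1$, \eqref{e:midz} gives $2\eta=\omega$ and $\alpha=\beta=\arctan\omega$, so $\partial_w\Phi=f(w)$. The first claim of the corollary thus follows from Theorem \ref{t:main}. For the second, the rescaled midpoint $(x,1-x)$ must satisfy $|1-x-\varphi(x)|\le\e$. This confines $x$ to an interval of length $2\e$, and $w$ to an interval of length $4\e$. The distribution functions converge uniformly, and $f\le f(0)$.
\end{proof}

\subsection{The cost of $G$}
Let $S$ be a continuous vector field on $(0,1)^2$ that is bounded or has nonnegative components. We have $dx\,dy=\frac12\,ds\,dw$. Using \eqref{e:velocity} and changing variables from $w$ to $u=\Phi$ gives
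\begin{equation}\label{e:flux}
\int_{(0,1)^2}J(\nabla G)\cdot S=\kappa\int_0^1\Big(\int_{\gamma^u}S\Big)\,du .
\end{equation}

\begin{lemma}\label{l:energy}
We have $\int_{(0,1)^2}\sigma(\nabla G)\le I(t)$.
\end{lemma}

\begin{proof}
Write $G^t$ to show the dependence on $t$, and let $G^4=(\sqrt x+\sqrt y)^2$. Put $\Sigma(t)=\int\sigma(\nabla G^t)$. The gradient of $G^4$ satisfies $\frac1p+\frac1q=1$, so $\Sigma(4)=0$. For $t<t'\le4$, convexity gives
\[
\sigma(\nabla G^t)\le\sigma(\nabla G^{t'})+J(\nabla G^t)\cdot\nabla G^{t'}-J(\nabla G^t)\cdot\nabla G^t .
\]
By \eqref{e:flux} and Proposition \ref{p:G}(a), the last two products have integrals $\kappa(t)t'$ and $\kappa(t)t$. So $\Sigma(t)\le\Sigma(t')+\kappa(t)(t'-t)$. Sum this over a partition of $[t,4]$ and let its mesh tend to zero.
\end{proof}

\section{Response to a small bonus}\label{s:resp}

We first recall why Theorem \ref{t:rate} holds. With $N=n+1$, the variable $L_n$ has the law of the largest eigenvalue of the $N\times N$ Laguerre unitary ensemble \cite{Jo}. That is,
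\[
\P(L_n\le\theta N)=c_N\,\theta^{N^2}\int_{[0,1]^N}\prod_{i<j}(y_i-y_j)^2\,e^{-N\theta\sum_iy_i}\,dy .
\]
The derivative in $\theta$ of $N^{-2}\log\P(L_n\le\theta N)$ is $1/\theta$ minus the expectation of $N^{-1}\sum_iy_i$ in this log-gas. The empirical measure of the log-gas converges to its equilibrium measure \cite{HP}. For $\theta\le4$ this has density $(2+\frac\theta2-\theta y)/(2\pi\sqrt{y(1-y)})$ and mean $\frac12-\frac\theta{16}$. So the derivative tends to $\kappa(\theta)$. Integrate from $t$ to $4$, and use that $\P(L_n\le4N)$ has a positive limit \cite{Jo}.

\begin{proof}[Proof of Theorem \ref{t:resp}]
For $\Psi:\cC\to\R$ let
\[
\mathcal Z_n(\Psi)=\P\big(L(\gamma)+\Psi(\gamma)\le tn\text{ for all lattice paths }\gamma\big).
\]
We first treat functions of the form
\begin{equation}\label{e:ellint}
\ell(\gamma)=\int_0^2h(s,\gamma(s))\,ds,
\end{equation}
where $h$ is continuous and vanishes for $s$ near $0$ and $2$. Then $\ell(\gamma)=\int_\gamma S$ for the field $S=h(x+y,y-x)\,(1,1)$. By Pr\'ekopa's theorem, $F_n(\e)=n^{-2}\log\mathcal Z_n(\e n\ell)$ is concave in $\e$. By Theorem \ref{t:rate}, $F_n(0)\to-I(t)$.

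Let $o=(\frac12,\frac12)$. For $\frac12\le\lambda<1$, the function $G^{(\lambda)}(v)=G(o+\lambda(v-o))$ is $C^1$ on the closed square. By Proposition \ref{p:G}(a), the components of its gradient are bounded below on the support of $S$, uniformly in $\lambda$. So for small $|\e|$, the field $W=\nabla G^{(\lambda)}-\e S$ has positive components. It also satisfies $\int_\gamma W+\e\ell(\gamma)\le t$ for every $\gamma$. Proposition \ref{p:barrier} gives
\[
\liminf_nF_n(\e)\ge-\int\sigma(\nabla G^{(\lambda)})-\int\Big(\sigma(\nabla G^{(\lambda)}-\e S)-\sigma(\nabla G^{(\lambda)})\Big).
\]
By Lemmas \ref{l:sigma} and \ref{l:energy}, the first integral is at most $\lambda^{-2}I(t)+\log(1/\lambda)$. The second integrand is at most $C|\e|$ in absolute value, uniformly in $\lambda$. Let $\lambda\uparrow1$, and then expand in $\e$, using bounded convergence both times. With \eqref{e:flux} we obtain, for $\e$ of either sign,
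\begin{equation}\label{e:lower}
\liminf_nF_n(\e)\ge-I(t)-\e\int J(\nabla G)\cdot S-o(|\e|)=-I(t)-\e\kappa\mu^*(\ell)-o(|\e|).
\end{equation}
For $\e>n^{-2}$, concavity gives
\[
\frac{F_n(\e)-F_n(0)}\e\le\frac{F_n(n^{-2})-F_n(0)}{n^{-2}}\le\frac{F_n(0)-F_n(-\e)}\e .
\]
Let $n\to\infty$ and then $\e\downarrow0$. By \eqref{e:lower}, the middle term tends to $-\kappa\mu^*(\ell)$. That is,
\begin{equation}\label{e:ratio}
\frac{\mathcal Z_n(\ell/n)}{\mathcal Z_n(0)}\longrightarrow e^{-\kappa\mu^*(\ell)}.
\end{equation}

Now let $\ell_n\to\ell$ be as in the theorem. The probability in question is $\mathcal Z_n(\tilde\ell_n/n)/\mathcal Z_n(0)$, where $\tilde\ell_n=n\log(1+\ell_n/n)$ also tends to $\ell$ uniformly. Curves in $\cC$ are $1$-Lipschitz, so $\ell$ is a uniform limit of functions of the form \eqref{e:ellint}. These include the constants. Hence, for large $n$, $\tilde\ell_n$ lies between two fixed functions of that form that are as close to $\ell$ as we like. Since $\mathcal Z_n$ is monotone, the theorem follows from \eqref{e:ratio}.
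\end{proof}

\section{The velocity of the conditional geodesic}\label{s:vel}

In this section we prove Theorem \ref{t:vel}. Fix $s\in(0,2)$ and let $k=\lfloor sn\rfloor$. Let $\mu_s^*$ be the law of $\gamma^U(s)$. It has no atoms, because $\Phi$ is continuous. Let $D_k$ be the set of $v\in\{0,\dots,n\}^2$ with $v_1+v_2=k$, and call $(v_2-v_1)/n$ the \emph{position} of $v$. Let $\cF$ be generated by the weights off $D_k$.

For $v\in D_k$ let $\Gamma^v$ be the heaviest path through $v$, and put $\Delta_v=\Delta(\Gamma^v)$. Every path meets $D_k$ exactly once, so $\Gamma^v$ and $b_v=tn-L(\Gamma^v)+X_v$ are $\cF$-measurable. The geodesic is the path $\Gamma^v$ of least slack.

The paths $\Gamma^v$ are \emph{ordered}: of any two, one lies weakly above the other at all times. Indeed, geodesics between lattice points are unique. So two of these paths that share a vertex before $D_k$ agree up to that vertex, and two that share a vertex after $D_k$ agree from that vertex on.

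As observed in \cite{BGS}, under $\hP(\cdot\mid\cF)$ the weights $X_v$, $v\in D_k$, are independent exponentials conditioned on $X_v\le b_v$. Since $\Delta_v=n(e^{b_v-X_v}-1)$, the slacks are then independent, and $\Delta_v$ is uniform on $[0,1/m_v]$, where
\[
m_v=\frac1{n(e^{b_v}-1)} .
\]
Define the random measure $\mathcal N_n=\sum_{v\in D_k}m_v\delta_{\Gamma^v}$ on $\cC$. For a function $\ell\ge0$ on $\cC$, put
\[
\Pi(\ell)=\hP\big(\Delta_v\ge\ell(\Gamma^v)\text{ for all }v\in D_k\bigm|\cF\big)=\prod_{v\in D_k}\big(1-m_v\ell(\Gamma^v)\big)_+ .
\]
We identify a function $h$ of the position with the function $h(\gamma(k/n))$ on $\cC$.

\begin{lemma}\label{l:quenched}
The following hold as $n\to\infty$, with convergence in $\hP$-probability.
\begin{enumerate}
\item[(a)] For each $C<\infty$, $\sup_{0\le\ell\le C}|\Pi(\ell)-e^{-\mathcal N_n(\ell)}|\to0$.
\item[(b)] $\mathcal N_n(h)\to\kappa\mu_s^*(h)$ if $h\ge0$ is continuous or is the indicator of an interval.
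\item[(c)] For an interval $K$ and $C>0$, the $\hP$-probability that two distinct vertices of $D_k$ with positions in $K$ both have $\Delta_v\le C$ is at most $(C\kappa\mu_s^*(K))^2+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $h$ of the position, the event defining $\Pi(h)$ says that $\Delta(\gamma)\ge h(\gamma(k/n))$ for all paths $\gamma$. So Theorem \ref{t:resp} gives
\begin{equation}\label{e:void}
\hE\,\Pi(h)\to e^{-\kappa\mu_s^*(h)}
\end{equation}
for continuous $h\ge0$. By monotonicity and the absence of atoms, this also holds for $h=a\mathbf 1_K$.

The function $a\mapsto\Pi(a\mathbf 1_K)$ is convex, being a product of nonnegative, nonincreasing convex functions. So $1-2\Pi(a\mathbf 1_K)+\Pi(2a\mathbf 1_K)\ge0$. This quantity equals $1$ if some $v$ with position in $K$ has $m_v\ge1/a$. By \eqref{e:void}, the probability of that event is at most
\[
\big(1-e^{-a\kappa\mu_s^*(K)}\big)^2+o(1)\le\big(a\kappa\mu_s^*(K)\big)^2+o(1).
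\]
Summing over a fine partition of $[-1,1]$ shows that $\max_vm_v\to0$ in probability. If $0\le a_v\le\e\le\frac12$, then $e^{-(1+\e)\sum a_v}\le\prod(1-a_v)\le e^{-\sum a_v}$, and the two bounds differ by at most $\e$. This proves (a).

By (a) and \eqref{e:void}, applied to $h$ and $2h$, the variable $e^{-\mathcal N_n(h)}$ has mean tending to $e^{-\kappa\mu_s^*(h)}$ and variance tending to zero. This proves (b). Given $\cF$, the probability in (c) is at most $\min\{1,(C\mathcal N_n(\mathbf 1_K))^2\}$, so (c) follows from (b).
\end{proof}

Let $\nu_n=\mathcal N_n/\mathcal N_n(1)$, a random probability measure on $\cC$.

\begin{lemma}\label{l:tv}
The total variation distance between the $\hP$-law of $(\Gamma_n,\Delta(\Gamma_n))$ and $(\hE\nu_n)\otimes\mathrm{Exp}(\kappa)$ tends to zero.
\end{lemma}

\begin{proof}
Given $\cF$, the probability that $\Gamma_n=\Gamma^v$ and $\Delta_v\in da$ is
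\[
m_v\mathbf 1_{am_v<1}\prod_{v'\ne v}(1-am_{v'})_+\,da\ \ge\ m_v\Pi(a)\,da .
\]
So the conditional law and $\nu_n\otimes\mathrm{Exp}(\kappa)$ have common mass at least
\[
\int_0^\infty\min\big\{\mathcal N_n(1)\Pi(a),\ \kappa e^{-\kappa a}\big\}\,da .
\]
By Lemma \ref{l:quenched}, $\mathcal N_n(1)\Pi(a)\to\kappa e^{-\kappa a}$ in probability for each $a$. By dominated convergence, the expectation of the integral tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vel}]
Part (iii) follows from Lemma \ref{l:tv}. Along a further subsequence, $\nu_n$ converges in law to a random probability measure $\nu$ on $\cC$. It has three properties.
\begin{itemize}
\item $\E\nu=\mu$, by Lemma \ref{l:tv}.
\item Almost surely, $\gamma(s)$ has law $\mu_s^*$ under $\nu$, by Lemma \ref{l:quenched}(b).
\item Almost surely, any two curves in the support of $\nu$ are ordered. This is because the ordered pairs form a closed subset of $\cC^2$, to which $\nu_n\otimes\nu_n$ gives full mass.
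\end{itemize}
The first two give (i).

For (ii), suppose that $\mu$-almost every curve is differentiable at $s$. By Fubini's theorem this holds for almost every $s$. Let $B(w)$ be the slope at time $s$ of the curve $\gamma^u$ that passes through position $w$. It is defined for $\mu_s^*$-almost every $w$.

\emph{Step 1: averaged velocities are deterministic.} Let $h\in C^1([-1,1])$ with $|h'|\le1$. For small $\e>0$ put $k'=\lfloor(s+\e)n\rfloor$ and
\[
\ell^\e(\gamma)=1+\frac{h(\gamma(s+\e))-h(\gamma(s))}\e,\qquad \ell_n(\gamma)=1+\frac{h(\gamma(k'/n))-h(\gamma(k/n))}{(k'-k)/n}.
\]
Then $\ell^\e$ is additive, $0\le\ell_n\le2$, and $\ell_n\to\ell^\e$ uniformly. For $\theta\in\{1,2\}$ consider the events
\[
\mathcal E=\{\Delta(\gamma)\ge\theta\ell_n(\gamma)\text{ for all }\gamma\}\ \subseteq\ \mathcal E'=\{\Delta_v\ge\theta\ell_n(\Gamma^v)\text{ for all }v\in D_k\}.
\]
Theorem \ref{t:resp} gives $\hP(\mathcal E)\to e^{-\theta\kappa\mu^*(\ell^\e)}$. Lemma \ref{l:quenched} gives $\hP(\mathcal E')=\hE\,\Pi(\theta\ell_n)\to\E e^{-\theta\kappa\nu(\ell^\e)}$.

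On $\cL_\delta\cap(\mathcal E'\setminus\mathcal E)$ some path $\gamma$ has $\Delta(\gamma)<\theta\ell_n(\gamma)$. If $v$ is its vertex on $D_k$, then
\[
\theta\ell_n(\Gamma^v)\le\Delta_v\le\Delta(\gamma)<\theta\ell_n(\gamma)\le4 .
\]
So $\ell_n(\Gamma^v)\ne\ell_n(\gamma)$, and the two paths pass through different vertices of $D_{k'}$. Both vertices lie on paths of slack at most $4$. Both paths pass through $v$, so for large $n$ the two positions differ by at most $3\e$.

Cover $[-1,1]$ by intervals $K$ of length $6\e$, spaced $3\e$ apart. Lemma \ref{l:quenched}(c), applied at time $s+\e$, gives
\[
\limsup_n\hP(\mathcal E'\setminus\mathcal E)\le16\kappa^2\sum_K\mu^*_{s+\e}(K)^2\le32\kappa^2\max_K\mu^*_{s+\e}(K).
\]
This tends to $0$ with $\e$, because $\Phi$ is uniformly continuous away from the corners.

Now let $\e\to0$. Almost surely, $\nu$-almost every curve is differentiable at $s$, since $\E\nu=\mu$. By bounded convergence, for $\theta=1,2$,
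\[
\E\exp\Big(-\theta\kappa\int h'(\gamma(s))\dot\gamma(s)\,d\nu\Big)=\exp\Big(-\theta\kappa\int h'B\,d\mu_s^*\Big).
\]
The exponential on the left with $\theta=1$ therefore has variance zero. So almost surely
\[
\int h'(\gamma(s))\,\dot\gamma(s)\,d\nu=\int h'B\,d\mu_s^* .
\]
Apply this to a countable family of functions $h'$ that is dense in the unit ball of $C([-1,1])$. It follows that, almost surely, the conditional mean of $\dot\gamma(s)$ given $\gamma(s)$ under $\nu$ is $B(\gamma(s))$.

\emph{Step 2: the position determines the curve.} Fix a realization of $\nu$ and a rational $s'\in(0,2)$. For each $w$, consider the curves in the support of $\nu$ with $\gamma(s)=w$, and the interval spanned by their values at time $s'$. The support is ordered, so these intervals have disjoint interiors for distinct $w$. Hence only countably many of them are nondegenerate. Take the union over $s'$ of these exceptional values of $w$. It is countable, so it is $\mu_s^*$-null. Thus under $\nu$ the whole curve is almost surely a function of $\gamma(s)$.

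By Step 1, $\dot\gamma(s)=B(\gamma(s))$ for $\nu$-almost every $\gamma$, and therefore for $\mu$-almost every $\gamma$. By (i), we also have $\bar\gamma(s)\in\cD$ for $\mu$-almost every $\gamma$. So $\gamma$ is tangent at time $s$ to a level curve of $\Phi$. This holds for almost every $s$, and Fubini's theorem gives (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} R. Basu and S. Ganguly. Connecting eigenvalue rigidity with polymer geometry: diffusive transversal fluctuations under large deviation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.
\bibitem{BGS} R. Basu, S. Ganguly and A. Sly. Delocalization of polymers in lower tail large deviation. \emph{Comm. Math. Phys.} 370, 2019. arXiv:1710.11623.
\bibitem{BGS2} R. Basu, S. Ganguly and A. Sly. Upper tail large deviations in first passage percolation. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{dGKW} J. de Gier, R. Kenyon and S. S. Watson. Limit shapes for the asymmetric five vertex model. \emph{Comm. Math. Phys.} 385, 2021. arXiv:1812.11934.
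\bibitem{DeZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, second edition, 1998.
\bibitem{DL} B. Derrida and J. L. Lebowitz. Exact large deviation function in the asymmetric exclusion process. \emph{Phys. Rev. Lett.} 80, 1998.
\bibitem{DZ} J.-D. Deuschel and O. Zeitouni. On increasing subsequences of i.i.d.\ samples. \emph{Combin. Probab. Comput.} 8, 1999.
\bibitem{GHZ} S. Ganguly, M. Hegde and L. Zhang. Brownian bridge limit of path measures in the upper tail of KPZ models. Preprint, 2023.
\bibitem{HP} F. Hiai and D. Petz. \emph{The Semicircle Law, Free Random Variables and Entropy}. Amer. Math. Soc., 2000.
\bibitem{Jo} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.
\bibitem{KP} R. Kenyon and I. Prause. Gradient variational problems in $\R^2$. \emph{Duke Math. J.} 171, 2022. arXiv:2006.01219.
\bibitem{Liu} Z. Liu. When the geodesic becomes rigid in the directed landscape. \emph{Electron. Commun. Probab.} 27, 2022.
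\bibitem{MS} \L. Ma\'slanka and P. \'Sniady. Second class particles and limit shapes of evacuation and sliding paths for random tableaux. \emph{Doc. Math.} 27, 2022. arXiv:1911.08143.
\bibitem{OT} S. Olla and L.-C. Tsai. Exceedingly large deviations of the totally asymmetric exclusion process. \emph{Electron. J. Probab.} 24, 2019. arXiv:1708.07052.
\bibitem{Pr} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem{Ro} H. Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete} 58, 1981.
\bibitem{St} R. P. Stanley. Two poset polytopes. \emph{Discrete Comput. Geom.} 1, 1986.
\bibitem{TX} A. Trofimova and L. Xu. Scaling properties of current fluctuations in periodic TASEP. arXiv:2507.17750.
\bibitem{VMB} P. Vivo, S. N. Majumdar and O. Bohigas. Large deviations of the maximum eigenvalue in Wishart random matrices. \emph{J. Phys. A} 40, 2007. arXiv:cond-mat/0701371.
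\end{thebibliography}
\end{document}
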